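\documentclass[11pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the singular set of Obstacle Problems for Master Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study obstacle problems for a class of Master equations, nonlocal in space and in time, for which no extension problem or monotonicity formula is available. The free boundary is shown to be a $C^{1,\beta}$ surface in space and time outside a closed singular set. At every singular point the solution has a unique quadratic blow-up, whose spatial part is continuous along the singular set and is attained at a uniform logarithmic rate. It follows that the singular points with nonzero spatial part lie, at each time, on $C^1$ manifolds of the expected dimensions. The points where the time derivative is discontinuous are also identified. These results cover stationary integro-differential operators with general smooth kernels, where the structure of the singular set was known for the fractional Laplacian only.
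\end{abstract}

\section{Introduction}\label{sec1}

Random walks whose jumps and waiting times are correlated are governed by a Master equation $Mu=0$ (see \cite{CS}), where
$$Mu(x,t)=\mathrm{p.v.}\int_0^\infty\!\!\int_{\R^n}\big(u(x,t)-u(x-y,t-\tau)\big)K(y,\tau)\,dy\,d\tau .$$
Stopping the walk optimally, with a smooth reward $\psi$, leads to the obstacle problem
$$\min\{Mu,\;u-\psi\}=0\qquad\text{in }\R^n\times\R .$$
This work concerns its free boundary when $K$ is even and smooth in $y$ and comparable to $(|y|^2+\tau)^{-\frac n2-1-s}$, $0<s<1$. Obstacles independent of time give back the stationary problem for every operator
$$Lu(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x-y)\big)k(y)\,dy$$
with an even smooth kernel comparable to $|y|^{-n-2s}$.

For the fractional heat operator, Athanasopoulos, Caffarelli and Milakis \cite{ACM} obtained the optimal regularity in space. They also proved the continuity of the time derivative and, at non-degenerate points, the smoothness of the free boundary, both under a density assumption (see also \cite{BDGP1}). The singular points were analysed in \cite{DGPT} for $s=\frac12$ and in \cite{BDGP2} for all $s$. For the fractional Laplacian the corresponding theory, modelled on \cite{C98}, is in \cite{GP}, \cite{BFR}, \cite{GR}, \cite{CSV} and \cite{FJ}. These works depend on a local extension and on its monotonicity formulas.

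For general kernels those tools are missing. The regular points were treated without them in \cite{CRS}, \cite{AR} and \cite{FRS}, but at the remaining points these papers give only an upper bound for $u-\psi$. To our knowledge, it was not known for any general class of kernels whether the solution has an expansion at such points, or what kind of set they form. We prove that at every singular point $(x_0,t_0)$
$$(u-\psi)(x_0+x,t_0+t)=x\cdot Ax-mt+o(|x|^2+|t|),\qquad t\le0,$$
with $A\ge0$ and $m\ge0$. The matrix $A$ has a logarithmic modulus of continuity along the singular set. Near $x_0$, the singular set at time $t_0$ lies on a $C^1$ manifold of dimension $\dim\ker A$. Our kernels must be smooth in $y$, and our lower bound excludes the Gaussian kernel of $(\partial_t-\Delta)^s$, for which \cite{BDGP2} remains the reference.

In \S\ref{sec2} we collect what is needed about the underlying L\'evy process. In \S\ref{sec3} we formulate the problem and write $u-\psi$ as an expected supremum. This representation goes back to Gittins \cite{Gi} and Bank and El Karoui \cite{BK} (see also \cite{FK}). The key step is \S\ref{sec4}, where a pathwise inequality shows that $Mu$ satisfies a Dini condition at each singular point; it takes the place of the monotonicity formulas. In \S\ref{sec5} we combine it with an improvement of convexity, in the manner of \cite{C77}, and obtain the expansion in space (Theorem \ref{thm:space}). The principle that the defect of convexity controls the motion of the blow-up appears, for local fully nonlinear equations, in Savin and Yu \cite{SY}. In \S\ref{SectionTime} we show, with no density assumption, that the time derivative is discontinuous exactly at the singular points with $m>0$ (Theorem \ref{thm:time}). The structure of the free boundary is obtained in \S\ref{sec7} (Theorem \ref{thm:fb}), where the regular part is handled by the boundary Harnack scheme of \cite{CRS} and \cite{RS2}.

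\section{Preliminaries}\label{sec2}

We write $z=(x,t)$, $\zeta=(y,\tau)$, $\|z\|=(|x|^2+|t|)^{1/2}$ and $N=n+2$. We set $Q_r(z_0)=\{\|z-z_0\|<r\}$ and $Q_r^-(z_0)=Q_r(z_0)\cap\{t\le t_0\}$, and omit the center when it is the origin. The kernel $K$ is measurable, vanishes for $\tau\le0$, is even and $C^3$ in $y$, and for some $\lambda>0$
\begin{equation}\label{K}
K(\zeta)\ge\lambda\|\zeta\|^{-N-2s},\qquad |D_y^jK(\zeta)|\le\lambda^{-1}\|\zeta\|^{-N-2s-j}\qquad(\tau>0,\ 0\le j\le3).
\end{equation}
This class is invariant under parabolic scaling. Neither homogeneity nor regularity in $\tau$ is assumed.

Let $Z_\sigma$, $\sigma\ge0$, be the pure jump L\'evy process with $Z_0=0$ and L\'evy measure $K\,d\zeta$, so that $-M$ generates $z-Z_\sigma$. Its law is absolutely continuous for $\sigma>0$ (\cite{Sa}, Theorem 27.7). Let $T_r$ be its exit time from $Q_r$. Given $q>0$, let $\Theta$ be an independent exponential time of rate $q$. For a stopping time $T\le\infty$, the occupation density $g_T$ is defined by
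$$g_T*w(z)=\E\int_0^{T\wedge\Theta}w(z-Z_\sigma)\,d\sigma .$$
Its mass is $|g_T|=q^{-1}\Pb(\Theta<T)$. The following facts are classical: Dynkin's formula, the Ikeda--Watanabe formula \cite{IW}, the minimum principle, and the existence of optimal stopping times \cite{PS}.

\begin{prop}\label{classical}
Let $w$ be bounded and continuous, with $Mw\in L^\infty$ in the sense of distributions.

(a) $w(z)=\E[w(z-Z_T);\,T<\Theta]+g_T*(Mw+qw)(z)$.

(b) If $E\cap\overline{Q_r}=\emptyset$, then $\Pb(Z_{T_r}\in E,\ T_r<\Theta)=\int_Eg_{T_r}*K$.

(c) If $Mw\ge-a$ near $z_1$ and $w\ge w(z_1)$ in $Q_r(z_1)$, then
$$\int_{\|\zeta\|\ge r}\big(w(z_1)-w(z_1-\zeta)\big)K(\zeta)\,d\zeta\ge-a .$$

(d) If $h$ is bounded and Lipschitz, then $V(z)=\sup_Tg_T*h(z)$ is Lipschitz, and the supremum is attained at the first entrance time of $z-Z$ into $\{V=0\}$.
\end{prop}

Fix smooth functions $0\le\varphi_r\le1$ with $\varphi_r=0$ in $Q_{r/2}$, $\varphi_r=1$ outside $Q_{3r/4}$ and $|M\varphi_r|\le Cr^{-2s}$.

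\begin{prop}\label{occupation}
(a) For every stopping time $T$,
$$\Pb(T_r\le T,\ T_r<\Theta)+q\int_{\|\zeta\|\ge r}g_T\le Cr^{-2s}|g_T| .$$

(b) If $qr^{2s}\le1$, then $|g_{T_r}|\ge cr^{2s}$, and
$$g_{T_r}(\zeta)\ge c\,\tau^{2s}r^{-N-2s}\qquad\text{for a.e. }\zeta\text{ with }\tau>0,\ \tfrac r4\le\|\zeta\|\le\tfrac r2 .$$
\end{prop}

\begin{proof}
For (a), apply Proposition \ref{classical}(a) to $\varphi_r$ at $z=0$, with the times $T\wedge T_r$ and $T$. Then $1=\Pb(T_r<\Theta)+q|g_{T_r}|\le(Cr^{-2s}+q)|g_{T_r}|$, which is the first part of (b).

Let $\eps\le r/16$ and let $K'$ be the restriction of $K$ to $\{2\eps<\|\zeta\|\le3r/4\}$. Consider the paths that leave $Q_\eps$ by such a jump and then stay within distance $\eps$ of the landing point. They remain in $Q_r$, so Proposition \ref{classical}(b) and the Markov property give $g_{T_r}\ge g_{T_\eps}*K'*g_{T_\eps}$. Take $\eps$ dyadic with $\sqrt\tau/16\le\eps\le\sqrt\tau/8$. Then $K'(\zeta-\zeta_1-\zeta_2)\ge cr^{-N-2s}$ for all $\zeta_1,\zeta_2\in Q_\eps$, and $|g_{T_\eps}|^2\ge c\tau^{2s}$.
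\end{proof}

Next we separate the large jumps. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Set $J_\rho=\chi(\|\zeta\|/\rho)K$ and $q_\rho=\int J_\rho$, so that $q_\rho$ is comparable to $\rho^{-2s}$. Let $G_\rho$ be the $q_\rho$-resolvent density of the process with L\'evy measure $K-J_\rho$. It inverts the operator $M+J_\rho*$. Hence $\int G_\rho*J_\rho=1$ and, for $w$ as in Proposition \ref{classical},
\begin{equation}\label{resolvent}
w=G_\rho*(J_\rho*w+Mw),\qquad H_\rho:=G_{2\rho}-G_\rho=G_{2\rho}*(J_\rho-J_{2\rho})*G_\rho .
\end{equation}

\begin{prop}\label{kernels}
There is $c_0>0$ such that, for all $t>0$, $R\ge0$ and $0\le j\le3$,
\begin{equation}\label{Gtail}
\int_{\{\tau\le t,\ \|\zeta\|\ge R\}}G_\rho\le Ct^se^{-c_0R/\rho},
\end{equation}
\begin{equation}\label{Hbound}
|D_y^jH_\rho(\zeta)|\le C\rho^{-N-2s-j}\,\tau_+^{2s}\,e^{-c_0\|\zeta\|/\rho}.
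\end{equation}
\end{prop}

\begin{proof}
By scaling let $\rho=1$. For $|\xi|\le c$ and $p\ge-c$ with $c$ small, the L\'evy--Khintchine formula and (\ref{K}) give
$$\int e^{\xi\cdot y-p\tau}G_1\,d\zeta=\Big(q_1+\int\big(1-e^{-p\tau}\cosh(\xi\cdot y)\big)(K-J_1)\,d\zeta\Big)^{-1}\le\frac{C}{1+p_+^s}.$$
Chebyshev's inequality, with $p=1/t$ if $t\le1$ and $p=-c$ if $t>1$, yields (\ref{Gtail}).

The function $J_1-J_2$ is supported in $\{\tau\ge0,\ \|\zeta\|\le2\}$ and has bounded $y$-derivatives up to order three. By (\ref{resolvent}), $|D_y^jH_1(\zeta)|$ is therefore at most a constant times the $G_2\otimes G_1$ measure of the set
$$\{(\zeta_1,\zeta_2):\ \tau_1,\tau_2\le\tau,\ \|\zeta_1\|+\|\zeta_2\|\ge\|\zeta\|-2\}.$$
Now (\ref{Hbound}) follows from (\ref{Gtail}), after decreasing $c_0$.
\end{proof}

Throughout, $w^\pm\ge0$ are the positive and negative parts of $w$, and
$$\omega(r):=\frac1{\log(2+1/r)} .$$
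Note that $\omega(r^a)\le C_a\,\omega(r)$ for every $a>0$. Unless we say otherwise, constants depend only on $n$, $s$, $\lambda$ and $\|\psi\|_{C^5}$.

\section{Formulation of the problem and basic properties of solutions}\label{sec3}

Let $\psi$ be bounded in $\R^{n+1}$ together with its derivatives up to order five. The solution of the obstacle problem is the least nonnegative supersolution above $\psi$, that is,
\begin{equation}\label{problem}
u(z)=\sup_T\E\,[\psi(z-Z_T);\,T<\infty].
\end{equation}
It satisfies $u\ge\psi$, $Mu\ge0$, and $Mu=0$ in $\{u>\psi\}$. We set
$$v=u-\psi,\qquad f=M\psi,\qquad\mu=Mu,\qquad\Lambda=\{v=0\},\qquad\Gamma=\partial\Lambda .$$

\begin{lemma}\label{apriori}
We have $0\le v\le C$, $|\nabla_{x,t}v|\le C$, $D_x^2v\ge-C$ and $\|f\|_{C^3}\le C$. Moreover $Mv=\mu-f$, where $0\le\mu\le C$ and $\mu=0$ outside $\Lambda$.
\end{lemma}

\begin{proof}
By (\ref{problem}), $u$ is a supremum of averages of translates of $\psi$, so it is bounded, Lipschitz and semiconvex. Thus $2u(x,t)-u(x+y,t-\tau)-u(x-y,t-\tau)\le C\min\{1,\|\zeta\|^2\}$, and $\mu\le C$ because $K$ is even in $y$.
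\end{proof}

\begin{remark}\label{stationary}
Let $k$ be even, with $k\ge\lambda|y|^{-n-2s}$ and $|D^jk|\le\lambda^{-1}|y|^{-n-2s-j}$ for $j\le3$. Take a smooth $\eta\ge0$ supported in $(1,2)$ with integral one. The kernel
$$K=\lambda\big(\tfrac n2+s\big)\|\zeta\|^{-N-2s}+\big(k(y)-\lambda|y|^{-n-2s}\big)|y|^{-2}\eta(\tau/|y|^2),\qquad\tau>0,$$
satisfies (\ref{K}) with another $\lambda$, and $\int K\,d\tau=k$. If $\psi=\psi(x)$, then $u=u(x)$ is the solution of $\min\{Lu,u-\psi\}=0$. So all our results apply to the stationary problem.
\end{remark}

The next lemma, a parabolic form of a positivity lemma of \cite{CRS}, will be used three times. The origin is an arbitrary point. For a function or a measure $w$ with bounded negative part, put
$$\cM_r(w)=r^{2s}\int_{\{t<-r^2\}}\frac{w^+}{\|z\|^{N+2s}},\qquad\cT_r(w)=\sum_{j\ge0}2^{-2sj}\,\|w^-\|_{L^\infty(Q_{2^jr})}.$$

\begin{lemma}\label{positivity}
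Let $b\ge0$ be a constant. Let either $w=\partial_\xi v+b$ with $\xi\in\R^{n+1}$, or $w=\partial_{\xi\xi}v+b$ with $\xi$ a unit vector of $\R^n$. There is $C_0$ such that if
$$\cM_r(w)>C_0\big(\cT_r(w)+(1+|\xi|)r^{2s}\big),$$
then $w\ge0$ in $Q_{r/2}$.
\end{lemma}

\begin{proof}
Replace the derivative by the forward difference quotient, or by the centered second difference quotient, of step $h>0$, and call the result $w_h$. This function is bounded and continuous, and $w_h\ge0$ on $\Lambda$. Outside $\Lambda$ we have $Mw_h\ge-C|\xi|$, since $\mu$ is nonnegative and vanishes there. Rescale so that $r=1$. The last inequality becomes $Mw_h\ge-a$, where $a=C|\xi|r^{2s}$ in terms of the original radius. Also $\cT_1(w_h)\le C\cT_1(w)$ for small $h$, and $\liminf_{h\to0}\cM_1(w_h)\ge\cM_1(w)$.

Suppose that $w_h<0$ somewhere in $Q_{1/2}$. Let $W=w_h+\varphi_1\sup_{Q_2}w_h^-$. Then $W$ has a negative minimum over $Q_2$, attained at some $z_1\in Q_{3/4}\setminus\Lambda$. For every $z$,
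$$W(z_1)-W(z)\le-w_h^+(z)+w_h^-(z)\mathbf 1_{\{z\notin Q_2\}} .$$
For $t<-1$ we have $\|z_1-z\|>\frac14$ and $K(z_1-z)\ge c\|z\|^{-N-2s}$. Proposition \ref{classical}(c), with radius $\frac14$, gives
$$-a-C\sup_{Q_2}w_h^-\le-c\,\cM_1(w_h)+C\,\cT_1(w_h).$$
This is impossible for small $h$ if $C_0$ is large.
\end{proof}

We now introduce the Gittins index of the problem. For $q\ge1$ put $F_q=f/q-v$ and
$$\gamma_q(z)=\inf_T\ \frac{g_T}{|g_T|}*F_q(z),$$
where $T$ ranges over the stopping times with $|g_T|>0$. Let $T_\Lambda$ be the first entrance time of $z-Z$ into $\Lambda$, and set
$$S(z)=\sup_{\sigma<\Theta}\gamma_q(z-Z_\sigma),\qquad\phi(z)=\Pb(\Theta<T_\Lambda).$$
Part (b) below is the representation of \cite{BK}, \cite{FK}. We include its short proof.

\begin{lemma}\label{index}
(a) $|\nabla_{x,t}\gamma_q|\le C$, $D_x^2\gamma_q\le C$ and $\Lambda=\{\gamma_q\ge0\}$.

(b) $v(z)=\E\,S^-(z)$ and $g_\infty*\mu(z)=\E\,S^+(z)$.

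(c) $|\nabla_{x,t}v|\le C\phi$ a.e., and $D_x^2v\ge-C\sup_U\phi$ in every open set $U$.
\end{lemma}

\begin{proof}
The bounds in (a) hold for $F_q$, and they pass to averages of translates and to infima. Since $Mv+qv=\mu-qF_q$,
\begin{equation}\label{dynkinv}
v(z)=\E[v(z-Z_T);\,T<\Theta]+g_T*(\mu-qF_q)(z).
\end{equation}
Hence $v=\sup_T q\,g_T*(-F_q)$, and the supremum is attained at $T_\Lambda$. Use the time $T_\Lambda$ of the point $z$ as a competitor at $z\pm h$. This gives $v(z+h)\ge v(z)-C|h|\phi(z)$ and, for spatial $h$, $v(z+h)+v(z-h)-2v(z)\ge-C|h|^2\phi(z)$. So (c) holds.

For $l\in\R$ let $v_l=\sup_Tq\,g_T*(l-F_q)$. By definition $\{v_l=0\}=\{\gamma_q\ge l\}$, which for $l=0$ completes (a). Fix $z$. The function $l\mapsto v_l(z)$ is convex and vanishes for $l\le\inf F_q$. By Proposition \ref{classical}(d) it has at $l$ a supporting line of slope $\Pb(\Theta<T^l)$, where $T^l$ is the entrance time into $\{\gamma_q\ge l\}$. This slope lies between $\Pb(S<l)$ and $\Pb(S\le l)$. Therefore $v_l=\E(l-S)^+$, and in particular $v=\E S^-$.

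For large $l$ the time $T=\infty$ is optimal, which gives $\E S=q\,g_\infty*F_q$. Thus $\E S^+=v+q\,g_\infty*F_q$, and this equals $g_\infty*\mu$ by (\ref{dynkinv}).
\end{proof}

\begin{defn}\label{singular}
A point $z_0\in\Gamma$ is singular if, for every $q\ge1$, zero is a supergradient of the semiconcave function $\gamma_q(\cdot,t_0)$ at $x_0$. The set of singular points is denoted by $\Sigma$, and the other points of $\Gamma$ are called regular.
\end{defn}

Since $\gamma_q=0$ on $\Gamma$, the condition says that $\gamma_q(x,t_0)\le C|x-x_0|^2$ for all $x$ and $q$. Hence $\Sigma$ is closed. Remark \ref{compare} shows that the definition agrees with the usual one.

\begin{lemma}\label{lipschitz}
Let $z_0$ be regular. Then for some $q$ and $c_1>0$, after a rotation in $x$, we have $\partial_n\gamma_q\le-c_1$ a.e. near $z_0$. In particular $\Lambda=\{x_n\le g(x',t)\}$ near $z_0$, with $g$ Lipschitz.
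\end{lemma}

\begin{proof}
For some $q$, the spatial superdifferential of $\gamma_q$ at $z_0$ is a compact convex set that does not contain zero. Separate it from zero by a hyperplane. By Lemma \ref{index}(a) the superdifferential is upper semicontinuous in $(x,t)$, so the separation persists near $z_0$.
\end{proof}

\section{A Dini estimate at singular points}\label{sec4}

In this section we show that the masses of $\mu$ at the dyadic scales around a singular point, normalized by the quadratic scaling, are summable. For $z_0\in\Gamma$ define
$$D(r)=\int_{Q_r}\frac{\tau_+^{2s}}{\|\zeta\|^{N+2s+2}}\;\mu(z_0-\zeta)\,d\zeta .$$

\begin{thm}\label{thm:dini}
Let $0<r_0\le1$, $q=r_0^{-2s}$ and $\delta>0$. Suppose that
\begin{equation}\label{hyp}
\gamma_q(z)\le\delta\|z-z_0\|^2\qquad\text{in }Q_{r_0}^-(z_0).
\end{equation}
Then, with $r_j=2^{-j}r_0$,
\begin{equation}\label{dini}
\sum_{j\ge0}r_j^{-2}\,g_{T_{r_j}}*\mu(z_0)\le\tfrac43\,\delta ,
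\end{equation}
and $D(r_0/2)\le C\delta$. In particular, $D(1)\le C$ at every singular point.
\end{thm}

\begin{proof}
Split the supremum defining $S^+=S^+(z_0)$ at the time $T_{r_j}$. That is, let
$$S_j'=\sup_{\sigma<T_{r_j}\wedge\Theta}\gamma_q^+(z_0-Z_\sigma),\qquad S_j''=\sup_{T_{r_j}\le\sigma<\Theta}\gamma_q^+(z_0-Z_\sigma),$$
with $S_j''=0$ if $T_{r_j}\ge\Theta$. We apply Lemma \ref{index}(b) at $z_0$ and at $z_0-Z_{T_{r_j}}$. By the strong Markov property,
$$g_{T_{r_j}}*\mu(z_0)=\E\,[S^+-S_j''].$$
Now $S^+=\max\{S_j',S_j''\}$, and $S_j'\le\delta r_j^2$ by (\ref{hyp}). So the difference $S^+-S_j''$ can be positive only when $S^+=S_j'\le\delta r_j^2$. Along every path, therefore,
$$\sum_jr_j^{-2}(S^+-S_j'')\le S^+\!\!\sum_{j:\ 0<S^+\le\delta r_j^2}\!\!r_j^{-2}\le\tfrac43\,\delta .$$
Taking expectations we get (\ref{dini}).

The sets $\{r_j/4\le\|\zeta\|<r_j/2\}$ cover $Q_{r_0/2}\setminus\{0\}$. Hence Proposition \ref{occupation}(b) turns (\ref{dini}) into $D(r_0/2)\le C\delta$. At a singular point, Lemma \ref{index}(a) gives (\ref{hyp}) with $r_0=1$ and $\delta=C$. Since $\mu$ is bounded, $D(1)\le C$.
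\end{proof}

\section{Second order expansion in space}\label{sec5}

We pass from the Dini estimate to an expansion of $v$ in two rounds. The first gives quadratic growth. This improves the convexity of $v$ near the point, which makes $\delta$ in (\ref{hyp}) small and gives a uniform rate.

In what follows $\rho$ and $\rho'$ are powers of two. Using (\ref{resolvent}), we write
$$v=P_\rho+R_\rho,\qquad P_\rho=G_\rho*(J_\rho*v-f),\qquad R_\rho=G_\rho*\mu\ge0 .$$
For $\rho\le1$, Lemma \ref{apriori} and (\ref{K}) give
\begin{equation}\label{Pbounds}
P_\rho-P_{2\rho}=H_\rho*\mu,\qquad|\partial_tP_\rho|\le C,\qquad|\nabla_{x,t}D_x^2P_\rho|\le C\rho^{-2},
\end{equation}
and the spatial derivatives of $P_1$ up to order three are bounded.

\begin{lemma}\label{expansion}
Let $z_0\in\Sigma$. Set $\eps(\rho)=D(\rho^{1/4})+\sqrt\rho$ and $\theta=2/(N+2s+2)$. There is a symmetric matrix $A\ge0$ such that, for $\rho\le1$ and $|x|\le\rho/2$,
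$$|D_x^2P_\rho(z_0)-2A|\le C\eps(\rho),\qquad|v(x_0+x,t_0)-x\cdot Ax|\le C\rho^2\eps(\rho)^\theta .$$
In particular $|A|\le C$ and $v(z)\le C\|z-z_0\|^2$ for all $z$.
\end{lemma}

\begin{proof}
Take $z_0=0$. By Theorem \ref{thm:dini}, $\eps(\rho)\le C$ and $\eps(\rho)\to0$ as $\rho\to0$. Put
$$a(\rho)=\rho^{-N-2s-2}\int\tau_+^{2s}\,e^{-c_0\|\zeta\|/\rho}\,\mu(-\zeta)\,d\zeta .$$
For $r\le1$ we have
$$\sum_{\rho\le r}\rho^{-N-2s-2}e^{-c_0\|\zeta\|/\rho}\le C\|\zeta\|^{-N-2s-2}e^{-c_0\|\zeta\|/2r}.$$
Splitting the integral at $\|\zeta\|=\sqrt r$ gives $\sum_{\rho\le r}a(\rho)\le C(D(\sqrt r)+r)$. Thus
\begin{equation}\label{asum}
\sum_{\rho'\le1}a(\rho')\le C,\qquad\sum_{\rho'\le\sqrt\rho}a(\rho')\le C\eps(\rho).
\end{equation}

\textit{Step I (The smooth part).} If $z\in Q_\rho^-$ and $\rho'\ge\rho$, the point $z+\zeta$ has time component at most $\tau$ and norm at least $\|\zeta\|-\rho'$. By (\ref{Hbound}),
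$$|D_x^jH_{\rho'}*\mu|\le C(\rho')^{2-j}a(\rho')\qquad\text{in }Q_\rho^-,\quad j\le3 .$$
We sum over $\rho'$, using (\ref{Pbounds}) and (\ref{asum}). It follows that $\nabla_xP_\rho(0)$ and $D_x^2P_\rho(0)$ converge, as $\rho\to0$, to limits $b$ and $2A$, with
$$|\nabla_xP_\rho(0)-b|\le C\rho\,\eps(\rho),\qquad|D_x^2P_\rho(0)-2A|\le C\eps(\rho).$$
It also follows that in $Q_\rho^-$ we have $|D_x^2P_\rho|\le C$ and
$$\rho\,|D_x^3P_\rho|\le C\rho+C\sum_{\rho\le\rho'\le1}\frac{\rho}{\rho'}\,a(\rho')\le C\eps(\rho).$$
In the last sum we separated the terms with $\rho'\le\sqrt\rho$ from the others.

\textit{Step II (Average estimate for the remainder).} If $z=\zeta'-\zeta$ lies in $Q_\rho^-$ and $\tau'\ge0$, then $|t|\le\tau$, $\tau'\le\tau$ and $\|\zeta'\|\ge\|\zeta\|-\rho$. By Fubini's theorem and (\ref{Gtail}),
$$\int_{Q_\rho^-}|t|^sR_\rho\,dz\le C\int\tau_+^{2s}\,e^{-c_0\|\zeta\|/\rho}\mu(-\zeta)\,d\zeta\le C\rho^{N+2s+2}\eps(\rho).$$

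\textit{Step III (Pointwise estimate).} By Step I and (\ref{Pbounds}), $D_x^2R_\rho\ge-C$ and $|\partial_tR_\rho|\le C$ in $Q_\rho^-$. Let $|x|\le\rho/2$ and $h\le\rho/4$. Then $R_\rho(x,0)$ exceeds its average over $B_h(x)\times(-h^2,-h^2/2)$ by at most $Ch^2$. By Step II,
$$0\le R_\rho(x,0)\le Ch^2+Ch^{-N-2s}\rho^{N+2s+2}\eps(\rho).$$
The choice $h=c\rho\,\eps(\rho)^{\theta/2}$ gives $R_\rho(x,0)\le C\rho^2\eps(\rho)^\theta$. Since $P_\rho(0)=-R_\rho(0)$, Taylor's formula for $P_\rho$ yields
$$|v(x,0)-b\cdot x-x\cdot Ax|\le C\rho^2\eps(\rho)^\theta,\qquad|x|\le\rho/2 .$$
As $v\ge0$, we must have $b=0$ and $A\ge0$. The growth bound follows because $v$ is bounded and Lipschitz in $t$.
\end{proof}

\begin{lemma}\label{convexity}
Let $z_0\in\Sigma$ and $\alpha_0=1/(2n+4)$. Then, for $r\le1$,
$$D_x^2v\ge-C\omega(r)^{\alpha_0},\qquad\partial_tv\le C\omega(r)^{\alpha_0}\qquad\text{in }Q_r(z_0).$$
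\end{lemma}

\begin{proof}
Take $z_0=0$. Let $w_0$ be $-\partial_tv$, or $\partial_{ee}v$ for a unit vector $e\in\R^n$. We know that $w_0\ge-C_1$ and $0\le v\le C_1\|z\|^2$ everywhere. Suppose that $w_0\ge-\delta$ in $Q_R$, where $R\le1$ and $0<\delta\le C_1$. Let $0<\eta\le\delta/4$ and $\rho\le R$, and put
$$w=w_0+\delta-\eta,\qquad\kappa=c\sqrt\delta\le\tfrac14,\qquad r=\rho/\kappa .$$

\underline{Case 1:} $w_0=\partial_{ee}v$. Let $x\perp e$, $|x|<\rho$ and $-2\rho^2<t<-\rho^2$. Then
$$\int_{-r}^r\Big(1-\frac{|\sigma|}r\Big)w(x+\sigma e,t)\,d\sigma\ge-\frac{2v(x,t)}r+(\delta-\eta)r\ge\frac{\delta r}2 ,$$
if $c$ is small. Integrating in $x$ and $t$, we get $\cM_\rho(w)\ge c\,\delta\kappa^{n+1+2s}$.

\underline{Case 2:} $w_0=-\partial_tv$. For $|x|<\rho$,
$$\int_{-r^2}^{-\rho^2}w(x,t)\,dt\ge-v(x,-\rho^2)+(\delta-\eta)(r^2-\rho^2)\ge\frac{\delta r^2}2 .$$
Integrating in $x$, we get $\cM_\rho(w)\ge c\,\delta\kappa^{n+2s}$.

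In both cases $\cM_\rho(w)\ge c\,\delta^{n+3}$. On the other hand, $\cT_\rho(w)+\rho^{2s}\le C\eta+C(\rho/R)^{2s}$. So Lemma \ref{positivity} applies with $\eta$ a small multiple of $\delta^{n+3}$ and $\rho$ a small multiple of $\delta^{(n+3)/2s}R$. It gives
$$w_0\ge-(\delta-c\,\delta^{n+3})\qquad\text{in }Q_{R'},\quad R'=c\,\delta^{(n+3)/2s}R .$$
We iterate, starting from $\delta=C_1$ and $R=1$. After $j$ steps, $\delta_j$ is comparable to $j^{-1/(n+2)}$ and $\log(1/R_j)\le Cj\log(j+1)\le Cj^2$. The lemma follows.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:space}
There is $\alpha=\alpha(n,s)>0$ with the following property. To every $z_0\in\Sigma$ corresponds a symmetric matrix $A(z_0)\ge0$ such that
\begin{equation}\label{main}
|v(x_0+x,t_0)-x\cdot A(z_0)x|\le C|x|^2\,\omega(|x|)^\alpha\qquad\text{for all }x\in\R^n .
\end{equation}
Moreover, $|A(z_1)-A(z_2)|\le C\omega(|z_1-z_2|)^\alpha$ for all $z_1,z_2\in\Sigma$.
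\end{thm}

\begin{proof}
Take $z_0=0$, $r\le\frac14$ and $q=r^{-2s}$. Let $\nu=g_T/|g_T|$ be any of the averages that define $\gamma_q$. By Proposition \ref{occupation}(a),
$$\int_{\|\zeta\|\ge\sqrt r}\nu\le Cq^{-1}r^{-s}=Cr^s .$$
Recall that $F_q=r^{2s}f-v$. We use Lemma \ref{convexity} in $Q_{2\sqrt r}$ and Lemma \ref{apriori} elsewhere. With $\delta=C\omega(r)^{\alpha_0}$ we get
$$D_x^2(\nu*F_q)\le\delta,\qquad\partial_t(\nu*F_q)\ge-\delta\qquad\text{in }Q_r .$$
These bounds do not depend on $T$, so they hold for the infimum $\gamma_q$. Since $\gamma_q(0)=0$ and zero is a spatial supergradient there,
$$\gamma_q(x,t)\le\gamma_q(x,0)+\delta|t|\le\delta\,(|x|^2+|t|)\qquad\text{in }Q_r^- .$$
Theorem \ref{thm:dini} now gives $D(r/2)\le C\omega(r)^{\alpha_0}$. Hence $\eps(\rho)\le C\omega(\rho)^{\alpha_0}$ in Lemma \ref{expansion}, and (\ref{main}) holds with $\alpha=\theta\alpha_0$.

Finally, for $z_1,z_2\in\Sigma$, Lemma \ref{expansion} and (\ref{Pbounds}) give
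$$|A(z_1)-A(z_2)|\le C\omega(\rho)^{\alpha_0}+C\rho^{-2}|z_1-z_2| .$$
If $|z_1-z_2|\le1$, we choose $\rho$ comparable to $|z_1-z_2|^{1/3}$. Otherwise we use $|A|\le C$.
\end{proof}

\section{Continuity of the time derivative}\label{SectionTime}

At a free boundary point $z_0$ the function $v(x_0,\cdot)$ has a minimum. Thus $\partial_tv$ is continuous at $z_0$ exactly when
$$m(z_0):=\operatorname*{ess\,lim\,sup}_{z\to z_0}|\partial_tv|$$
vanishes. We show that $m(z_0)$ is the remaining coefficient of the blow-up.

\begin{thm}\label{thm:time}
At every regular point $m=0$. At every singular point $z_0$,
\begin{equation}\label{full}
v(x_0+x,t_0+t)=x\cdot A(z_0)x-m(z_0)\,t+o(|x|^2+|t|),\qquad t\le0 .
\end{equation}
If $m(z_0)=0$, then (\ref{full}) holds for $t>0$ as well.
\end{thm}

\begin{proof}
Take $z_0=0\in\Gamma$, and let $m^\pm$ be the essential upper limit of $(\partial_tv)^\pm$ at the origin. We claim that, as $r\to0$,
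\begin{equation}\label{conc}
m^\pm>0\quad\Longrightarrow\quad\partial_tv(rx,r^2t)\to\pm m^\pm\quad\text{in }L^1_{loc}(\{t<0\}).
\end{equation}
Let $0<\eta<m^\pm$ and $w=m^\pm-\eta\mp\partial_tv$. By dominated convergence, $\cT_\rho(w)\le C\eta+o(1)$ as $\rho\to0$. By the definition of $m^\pm$, the function $w$ is not nonnegative in any neighborhood of the origin. So Lemma \ref{positivity} forces $\cM_\rho(w)\le C\eta+o(1)$. As $\eta$ is arbitrary, $\cM_\rho(m^\pm\mp\partial_tv)\to0$. The negative part of $m^\pm\mp\partial_tv$ has essential limit zero at the origin. Taking for $\rho$ an arbitrarily small fixed multiple of $r$, we obtain (\ref{conc}).

At a regular point, $\Lambda$ has positive density in $Q_r^-$ by Lemma \ref{lipschitz}, and $\partial_tv=0$ a.e. on $\Lambda$. Hence (\ref{conc}) gives $m^\pm=0$.

At a singular point, $m^+=0$ by Lemma \ref{convexity}, so $m=m^-$. The functions $v_r=r^{-2}v(rx,r^2t)$ are locally bounded by Lemma \ref{expansion}. They are uniformly semiconvex in $x$ and uniformly Lipschitz in $t$, and so locally equicontinuous. Every limit equals $x\cdot Ax$ at $t=0$, by (\ref{main}). By (\ref{conc}), its time derivative is $-m$ for $t<0$. If $m=0$, its time derivative vanishes everywhere.
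\end{proof}

\section{Free boundary regularity}\label{sec7}

We are now in a position to describe the whole free boundary.

\begin{thm}\label{thm:fb}
Let $K$ satisfy (\ref{K}), and let $u$ be the solution (\ref{problem}).

(i) Near each regular point, after a rotation in $x$, $\Lambda=\{x_n\le g(x',t)\}$, where $g$ is $C^{1,\beta}$ in $(x',t)$ for some $\beta>0$.

(ii) Let $z_0\in\Sigma$ and $d=\dim\ker A(z_0)<n$. Near $x_0$, the set $\Sigma\cap\{t=t_0\}$ is contained in a $d$-dimensional $C^1$ manifold whose tangent planes have modulus of continuity $C\omega^\alpha$.

(iii) With $z_0$ as in (ii), write $x=(x',x'')\in\ker A(z_0)\times\ker A(z_0)^\perp$. For every $\eps>0$, in some neighborhood of $z_0$ the set $\Sigma$ is contained in a graph $x''=g(x',t)$ with parabolic Lipschitz constant at most $\eps$.
\end{thm}

For part (i) we first need the behavior of $\phi$ near a regular point, which we take to be the origin. Until the end of the proof of (i), constants may depend on this point. They remain valid when the origin is moved to any nearby free boundary point. Let $q$ be as in Lemma \ref{lipschitz}, and for a large constant $\ell$ set
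$$\Phi(r)=\sup_{Q_r}\phi,\qquad E_r=Q_{r/2}\big((\ell re_n,-2r^2)\big).$$

\begin{lemma}\label{doubling}
There are $r_0>0$ and $\kappa\in(0,2s)$ such that, for $r\le r_0$ and $R\ge r$,
\begin{equation}\label{nondeg}
v\ge c\,r\,\Phi(r)\quad\text{in }E_r,
\end{equation}
\begin{equation}\label{doub}
\Phi(R)\le C(R/r)^{2s-\kappa}\,\Phi(r),\qquad\Phi(r)\ge c\,r^{2s-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{lipschitz} and \ref{index}(a), we can fix $\ell$ large and then $r_0$ small, with $qr_0^{2s}\le1$, so that
\begin{equation}\label{shift}
\gamma_q(z'-\zeta)\le\gamma_q(z-\zeta)-r\qquad\text{for }z\in Q_r,\ z'\in E_r,\ \|\zeta\|\le r_0,\ r\le r_0 .
\end{equation}
In particular $E_r\cap\Lambda=\emptyset$.

Let $z\in Q_r$ and $T=T_\Lambda\wedge T_{r_0}$, where $T_\Lambda$ refers to the starting point $z$. By Proposition \ref{occupation}(a),
$$\phi(z)\le\Pb(\Theta<T)+\Pb(T_{r_0}\le T,\ T_{r_0}<\Theta)\le C\,\Pb(\Theta<T).$$
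On the event $\{\Theta<T\}$, (\ref{shift}) gives $S(z')\le-r$ for every $z'\in E_r$. Hence $\Pb(S(z')\le-r)\ge c\,\Phi(r)$. This shows that $\phi\ge c\,\Phi(r)$ in $E_r$ and, by Lemma \ref{index}(b), it gives (\ref{nondeg}).

Let $r_j=2^{-j}r_0$ and $r=r_i/2\ell$. The center $z'$ of $E_r$ lies in $Q_{r_i}$. The sets $E_{r_j}$, $j<i$, are disjoint and lie in the past of $E_r$. By Propositions \ref{classical}(b) and \ref{occupation}(b), with probability at least $c(r_i/r_j)^{2s}$ the process $z'-Z$ leaves $E_r$ before time $\Theta$ by a jump into $E_{r_j}$. Therefore
$$\Phi(r_i)\ge\phi(z')\ge c\sum_{j<i}(r_i/r_j)^{2s}\,\Phi(r_j).$$
So the numbers $b_j=r_j^{-2s}\Phi(r_j)$ satisfy $b_i\ge c\sum_{j<i}b_j$. Their partial sums grow at each step by a factor at least $1+c$, and thus $b_i\ge c\,2^{\kappa(i-j)}b_j$ for some $\kappa\in(0,2s)$. For $i=0$ we have $\Phi(r_0)\ge\phi(z')\ge q|g_{T_{r/2}}|\ge c$. Since $\Phi\le1$, (\ref{doub}) follows.
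\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fb}]
\textit{Step I: A cone of monotonicity at regular points.} Let $r$ be small and
$$Y_r=\{|x'|<r/4,\ |x_n|<\ell r,\ |t+2r^2|<r^2/8\}\subset Q_{2\ell r}\cap\{t<-r^2\}.$$
The segments of $Y_r$ parallel to $e_n$ start in $\Lambda$ and end in $E_r$. By (\ref{nondeg}),
\begin{equation}\label{mass}
r^{-N}\int_{Y_r}\partial_nv\ge c\,\Phi(r).
\end{equation}
By Lemma \ref{index}(c), $|\nabla_{x,t}v|\le C\Phi(R)$ and $\partial_{nn}v\ge-C\Phi(R)$ in $Q_R$. We integrate the second inequality in $x_n$, starting from the interior of $\Lambda$, and use (\ref{doub}). This gives
$$\partial_nv\ge-C\min\{1,R\}\,\Phi(R)\qquad\text{in }Q_R,\quad\text{for all }R>0.$$

Let $e$ be a unit vector in the variables $(x',t)$, and let $w=\partial_nv\pm\eps_0\partial_ev$. By (\ref{mass}) and (\ref{doub}), $\cM_r(w)\ge(c-C\eps_0)\Phi(r)$, while
$$\cT_r(w)+r^{2s}\le C\Phi(r)\Big(r^\kappa+\sum_{j\ge0}2^{-\kappa j}\big(\min\{1,2^jr\}+\eps_0\big)\Big).$$
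For $\eps_0$ and $r$ small, Lemma \ref{positivity} applies. So there is $\rho_0>0$ such that $|\partial_ev|\le\eps_0^{-1}\partial_nv$ in $Q_{\rho_0}$.

\textit{Step II: The cone opens at a geometric rate.} Let $\rho_i=(4\ell)^{-i}\rho_0$. The number $\vartheta\in(\frac34,1)$, with $\vartheta>(4\ell)^{-\kappa/2}$, and the integer $i_0$ will be fixed below. We construct nested intervals $[a_i,b_i]$ of length $d_i=2\eps_0^{-1}\vartheta^{(i-i_0)_+}$ such that
\begin{equation}\label{osc}
a_i\,\partial_nv\le\partial_ev\le b_i\,\partial_nv\qquad\text{in }Q_{\rho_i}.
\end{equation}
For $i\le i_0$ this is Step I. Assume (\ref{osc}) up to some $i\ge i_0$, and let $r=\rho_i/2\ell$.

The functions $\partial_ev-a_i\partial_nv$ and $b_i\partial_nv-\partial_ev$ add up to $d_i\partial_nv$. So one of them, call it $w_1$, has at least half of the integral of $d_i\partial_nv$ over $Y_r$. Put
$$w=w_1-(1-\vartheta)d_i\,\partial_nv ,$$
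which is a directional derivative of $v$. By (\ref{mass}), $\cM_r(w)\ge c\,d_i\Phi(r)$. For $j\le i$, the inductive hypothesis gives $w^-\le C(d_j-d_{i+1})\Phi(\rho_j)$ in $Q_{\rho_j}$. For $R\ge\rho_0$ we have $w^-\le C\Phi(R)$ in $Q_R$. By (\ref{doub}),
$$\cT_r(w)+r^{2s}\le C\,d_i\Phi(r)\sum_{j\ge0}(4\ell)^{-\kappa j}(\vartheta^{-j}-\vartheta)+C(4\ell)^{-\kappa i}\,\Phi(r).$$
The series tends to zero as $\vartheta\to1$, and $(4\ell)^{-\kappa i}\le(4\ell)^{-\kappa i_0}d_i$. So, for $\vartheta$ close to one and $i_0$ large, Lemma \ref{positivity} gives $w\ge0$ in $Q_{r/2}=Q_{\rho_{i+1}}$. This is (\ref{osc}) for $i+1$.

By (\ref{osc}), $-b_i\le\partial_eg\le-a_i$ a.e. in a parabolic neighborhood of the origin of size $c\rho_i$. The same holds around every nearby free boundary point. Thus $\nabla_{x',t}g$ is H\"older continuous, and (i) is proved.

\textit{Step III: The singular set at a fixed time.} For $z_i\in\Sigma$ write $p_i(x)=(x-x_i)\cdot A(z_i)(x-x_i)$. Let $t_1=t_2=t_0$ and $h=|x_1-x_2|$. By (\ref{main}), $|p_1-p_2|\le Ch^2\omega(h)^\alpha$ in $B_h(x_2)$. Hence
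$$|D^j(p_1-p_2)(x_2)|\le Ch^{2-j}\omega(h)^\alpha,\qquad j=0,1,2 .$$
By Whitney's extension theorem (\cite{St}, Chapter VI) there is $F\in C^2(\R^n)$, whose Hessian has modulus $C\omega^\alpha$, such that $\nabla F=0$ and $D^2F=2A$ on $\Sigma\cap\{t=t_0\}$. The matrix $D^2F(x_0)$ has rank $n-d$. The implicit function theorem, applied to $n-d$ components of $\nabla F$, gives (ii).

\textit{Step IV: The singular set in space and time.} Let $z_1,z_2\in\Sigma$, $h=\|z_1-z_2\|$ and $R\ge1$. Since $v$ is Lipschitz in time, (\ref{main}) gives
$$|p_1-p_2|\le Ch^2+C(Rh)^2\omega(2Rh)^\alpha\qquad\text{in }B_{Rh}(x_2).$$
Evaluating the gradient of $p_1-p_2$ at $x_2$, we get
$$|A(z_1)(x_1-x_2)|\le Ch\big(R^{-1}+R\,\omega(2Rh)^\alpha\big).$$
The right hand side is $o(h)$ for a suitable choice of $R=R(h)$. As $A$ is continuous on $\Sigma$, it follows that $|x_1''-x_2''|\le o(1)\|z_1-z_2\|$ when $z_1,z_2\to z_0$. Thus $\Sigma$ is, near $z_0$, the graph of a function of $(x',t)$ with arbitrarily small parabolic Lipschitz constant. Extending this function gives (iii).
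\end{proof}

\begin{remark}\label{compare}
Consider the stationary problem with a homogeneous kernel. By \cite{CRS}, at each free boundary point either $v$ grows like $r^{1+s}$, or it is $O(r^{1+s+\beta})$ for some $\beta>0$. The points of $\Sigma$ are of the second kind, by (\ref{main}). At a point outside $\Sigma$ we have $L\phi=q(1-\phi)\ge0$ in a $C^{1,\beta}$ domain. The Hopf lemma of \cite{RS1} then gives $\Phi(r)\ge cr^s$, and by (\ref{nondeg}) the point is of the first kind. So $\Sigma$ is exactly the set of points left open in \cite{CRS}.
\end{remark}

\begin{remark}
Nothing can be said in general about the points where $A=0$. If $\psi\le0$, then $u=0$ and $v=-\psi$. Hence every closed nowhere dense set is the singular set of some solution, with $A\equiv0$ (compare \cite{FR}). In the same way, every closed subset of a $d$-dimensional subspace occurs in (ii).
\end{remark}

For the fractional Laplacian, the points with $A=0$ are excluded in \cite{BFR} by a concavity condition on the obstacle. We end with the corresponding statement for other kernels. Its hypothesis on $L$ holds for all homogeneous kernels that are close enough to the isotropic one in $C^j(S^{n-1})$, with $j$ large. Indeed $\Delta|x|^{2s-n}>0$, and the Fourier transform of the fundamental solution is the reciprocal of the symbol.

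\begin{cor}
Let $n\ge2$ and let $L$ be as in Remark \ref{stationary}, with fundamental solution $\overline G$ subharmonic in $\R^n\setminus\{0\}$. Let $\psi=\psi(x)$ be such that $\{\psi>0\}$ is bounded and nonempty, and $\Delta\psi\le-c_2<0$ there. Then $\operatorname{tr}A\ge c_2/2$ on $\Sigma$. Consequently the free boundary consists of a locally $C^{1,\beta}$ hypersurface and of a compact set that is covered by finitely many $C^1$ hypersurfaces.
\end{cor}

\begin{proof}
By (\ref{Hbound}), and since $n>2s$, the series $\overline G=\sum_\rho\int H_\rho\,d\tau$ converges in $C^2_{loc}(\R^n\setminus\{0\})$, and $\overline G\le C|x|^{2s-n}$. The process is therefore transient. By (\ref{problem}), $u>0$ everywhere and $u\to0$ at infinity. In particular $\Lambda\subset\{\psi>0\}$.

The spatial marginal of $G_\rho*J_\rho$ is a probability density bounded by $C\rho^{-n}$. So $G_\rho*J_\rho*u\to0$ as $\rho\to\infty$, and (\ref{resolvent}) gives
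$$P_\rho=\sum_{\rho'\ge\rho}H_{\rho'}*\mu-\psi .$$
Let $x_0\in\Sigma$. The series $\sum_\rho|D_x^2H_\rho|*\mu(x_0)$ converges, by (\ref{asum}) for $\rho\le1$ and by the boundedness of $\mu$ for $\rho>1$. Lemma \ref{expansion} then yields
$$2\operatorname{tr}A(x_0)=\int_{\R^n}\Delta\overline G(y)\,\mu(x_0-y)\,dy-\Delta\psi(x_0)\ge c_2 .$$
The rest follows from Theorem \ref{thm:fb}.
\end{proof}

\end{document}
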